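\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\ccO{{\mathcal O}}
\def\ccL{{\mathcal L}}
\def\H{{\rm H}}
\def\ra{\rightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\wt}{wt}

\title{Small Contractions of Symplectic Sixfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the small contractions of six-dimensional symplectic manifolds,
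locally over the base. Every such contraction is toric hyperk\"ahler. There are
exactly four singular models: two Mukai contractions, and the varieties attached
to the complete graph on four vertices and to this graph with an edge removed.
This describes small symplectic contractions of any dimension outside
codimension $8$. It also shows that every flop of symplectic sixfolds is locally
a composition of Mukai flops. We give an example in which no such factorization
exists globally.
\end{abstract}

\tableofcontents

\section{Introduction}

All varieties are complex.

\begin{defn}
A {\em symplectic manifold} is a smooth quasi-projective variety $X$ with a
closed non-degenerate algebraic $2$-form $\sigma$. A {\em contraction} of $X$ is
a projective birational morphism $f:X\ra Y$ onto a normal variety. It is
{\em small} if its exceptional locus has codimension at least $2$.
\end{defn}

Small contractions are the maps which underlie flops. In dimension four they
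have a single local model [WW]. Here we determine the models in dimension six.

Let $\Gamma$ be a connected graph with four vertices and $m$ oriented edges,
without loops or multiple edges. The torus $K=\H_1(\Gamma,\Z)\otimes\C^*\subset(\C^*)^m$
acts on $T^*\C^m$ with a moment map $\mu$. Put
$$Y_\Gamma=\mu^{-1}(0)/\!/K,\qquad X_{\Gamma,\theta}=\mu^{-1}(0)/\!/_\theta K .$$
For a generic character $\theta$, the map $X_{\Gamma,\theta}\ra Y_\Gamma$ is a
small contraction of a symplectic sixfold [BD], [HS]. Write $M_k$ for the closure
of the minimal nilpotent orbit of $\mathfrak{sl}_k$, which is resolved by
$T^*\P^{k-1}$. We obtain five varieties.
$$\begin{array}{l|c|c|l}
\Gamma & Y_\Gamma & \text{rank of }\Cl(Y_\Gamma) & \text{singular locus}\\ \hline
\text{a tree} & \C^6 & 0 & \text{empty}\\
\text{a triangle with a tail} & M_3\times\C^2 & 1 & \text{a smooth surface}\\
\text{a square} & M_4 & 1 & \text{a point}\\
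K_4\text{ minus an edge} & Y_5 & 2 & \text{two surfaces}\\
K_4 & Y_6 & 3 & \text{four surfaces}
\end{array}$$

Our results are as follows.

\begin{thm}\label{main}
Let $f:X\ra Y$ be a small contraction of a symplectic manifold of dimension $6$
and let $y\in Y$. Over a neighbourhood of $y$, the map $f$ is analytically
isomorphic to some $X_{\Gamma,\theta}\ra Y_\Gamma$ over a neighbourhood of the
vertex.
\end{thm}

\begin{cor}\label{main-cor}
(i) Let $X\ra Y$ be a small contraction of a symplectic manifold of dimension
$2n\ge6$. Outside a closed subset of codimension at least $8$, the variety $Y$ is
locally analytically isomorphic to some $Y_\Gamma\times\C^{2n-6}$.\\
(ii) A birational map of projective symplectic sixfolds is a composition of
flops, each of which is a composition of Mukai flops locally analytically over
its base.
\end{cor}

In dimension four every flop is globally a Mukai flop. This fails in dimension six.

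\begin{thm}\label{ex-thm}
There is a quasi-projective symplectic sixfold which admits a non-trivial flop
but no Mukai flop.
\end{thm}

\begin{rem}
Wierzba [Wie] classified symplectic contractions in codimension $2$, and Wierzba
and Wi\'sniewski [WW] classified the small contractions of fourfolds. In higher
dimension, isolated singularities were studied in [CMSB] and [BF]. Li and Li [LL]
recently proved that the only one with a projective symplectic resolution is
$M_{n+1}$. The difficulty in Theorem \ref{main} lies at the points where a family
of planes degenerates or several such families meet.

We rely on the recent theorems of Xu and Zhuang [XZ] and of Odaka [Od], which
build on [NO] and show that symplectic singularities are cones. We also use
Namikawa's characterization of toric hyperk\"ahler varieties [Na3]. The idea of
studying the source of the $\C^*$-action comes from [BF] and [LL]. The main new
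step is that divisors which miss the source can be deleted one at a time without
leaving the class of varieties under consideration. This permits an induction on
the class group.
\end{rem}

\begin{rem}
We do not treat divisorial contractions. Small contractions of larger dimension
need not be toric, as $T^*Gr(2,5)$ shows. We do not know what happens in
dimension $8$.
\end{rem}

\section{Symplectic Cones}

In this section we reduce Theorem \ref{main} to a statement about graded rings.

\subsection{Basic Facts}

Let $f:X\ra Y$ be a small contraction of a symplectic sixfold. We shall use the
following results.

\medskip\noindent
(A) By [Kal], $Y$ is a finite union of symplectic leaves and is formally a product
along each leaf. The map $f$ is semismall and its fibres are isotropic. We have
$R^if_*\ccO_X=0$ for $i>0$. As $f$ is small, the leaves in $\Sing Y$ have
dimension $0$ or $2$. By [WW], near a point of a $2$-dimensional leaf $f$ is
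isomorphic to $T^*\P^2\times\C^2\ra M_3\times\C^2$. By Moser's argument we may
assume that the symplectic forms correspond. At such a point the fibre is a
plane, the flop is the Mukai flop, and the local class group has rank at most one.

\medskip\noindent
(B) Every $f$-exceptional rational curve $C$ moves in a family of dimension at
least $4$ [Wie, Cor.~1.2]. Suppose that $C$ is smooth, with normal bundle $N$. If
$h^0(N)=4$, then the Hilbert scheme is smooth at $C$. In any case
$\H^0(N(-1))\ne0$. Indeed, the universal curve has dimension at least $5$ and maps
to the exceptional locus, which has dimension at most $4$. So $C$ moves with a
point fixed.

\begin{defn}
A {\em cone} is an affine sixfold $Y=\Spec R$ which is the target of a small
contraction of a symplectic manifold, together with a grading
$R=\bigoplus_{k\ge0}R_k$ such that $R_0=\C$ and $\sigma$ has weight $2$. Its
{\em rank} $\rho$ is the rank of $\Cl(Y)$. It is {\em balanced} if the group of
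graded automorphisms of $R$ is reductive.
\end{defn}

\noindent
(C) The Cox ring of a cone is finitely generated. For $\xi\in\Cl(Y)_\Q$ we
therefore have a small modification
$$X_\xi=\Proj\bigoplus_k\H^0(Y,\ccO(k\xi))\ra Y .$$
For $\xi$ outside finitely many hyperplanes, $X_\xi$ is a symplectic manifold
[Na1], [Na2]. We call these manifolds the {\em resolutions} of $Y$. Every $X_\xi$ is
dominated by a resolution, so (A) applies to it. Every connected group acting on
$Y$ acts on all the $X_\xi$. We identify the prime divisors of $X_\xi$ with those
of $Y$.

\subsection{Reduction to Balanced Cones}

\begin{prop}\label{reduction}
Let $f:X\ra Y$ and $y$ be as in Theorem \ref{main}. There is a balanced cone $Y_0$
such that $f$ is analytically isomorphic, near $y$, to a resolution of $Y_0$ near
the vertex. The completed local rings are isomorphic as Poisson algebras. The rank
of any cone equals the rank of the class group of its completed local ring.
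\end{prop}

\begin{proof}
We may assume that $y$ is singular. By [XZ, Thm.~6.2] and [Od, Cor.~1.3] there is
a K-polystable affine symplectic variety $Y_0=\Spec R$ with the same analytic germ
and the same formal Poisson germ as $(Y,y)$. It is positively graded by {\em real}
numbers, and its symplectic form has weight $2$. Its regular locus carries a
hyperk\"ahler cone metric $g$, whose radial field $r\partial_r$ induces the
grading. The function $r^2$ is a K\"ahler potential and extends to a locally bounded
plurisubharmonic function on $Y_0$. Moreover $r$ is comparable to a continuous
proper function vanishing only at the vertex.

Let $h_1,\dots,h_s$ generate the ideal of $\Sing Y_0$. Put $\Phi=\sum|h_i|^2$ and
let $\mathcal A$ be the regular part of $\{1<r<2\}$. The polynomial estimate for
the metric in [Od, \S2.3] says that on $\mathcal A$ the metric $g$ dominates
$c\,\Phi^N$ times the Euclidean metric, for some $c,N>0$.

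The next claim is proved in [LL] for isolated singularities, and in [NO] under
global hypotheses. We need it without these restrictions.

\begin{claim}
The grading is integral.
\end{claim}

Put $v=\log\Phi$, and scale $\Phi$ so that $v\le0$ on a large compact set. Let
$e_L$ be the function equal to $|\nabla v|_g^2$ where $v>-L$, and to $0$ elsewhere.
We first show that
\begin{equation}\label{energy}
\int_{\mathcal A}e_L\,d{\rm vol}_g=o(L)\qquad(L\ra\infty).
\end{equation}
Let $\omega$ be the K\"ahler form. Let $\kappa_L(s)=s+s^2/2L$ for $s\ge-L$ and
$\kappa_L(s)=-L/2$ for $s\le-L$. The functions $\kappa_L(v)$ are plurisubharmonic
and decrease to $v$, and
$$dd^c\kappa_L(v)=(1+v/L)_+\,dd^cv+L^{-1}\,1_{\{v>-L\}}\,dv\wedge d^cv .$$
Wedge this with $\omega^5$. The left side converges to $dd^cv\wedge\omega^5$ [Dem,
Ch.~III]. The first term on the right converges to the restriction of this measure
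to the regular locus. The current $dd^cv$ has no mass on $\Sing Y_0$, by the support
theorem. This property is preserved by wedging with $dd^c$ of a bounded
plurisubharmonic function [Vu]. So the last term tends to zero, which proves
(\ref{energy}).

The vector fields $\zeta_1,\zeta_2,\zeta_3$, obtained by applying $I,J,K$ to
$r\partial_r$, span a copy of $\mathfrak{sp}(1)$. They are Killing fields of length
$r$ which preserve $r$. For $w$ in the plane spanned by $\zeta_2$ and $\zeta_3$,
write $e^wx$ for the time one flow of $w$ starting at $x$. For $x\in\mathcal A$ let
$\delta(x)$ be the radius of the largest disc on which $w\mapsto e^wx$ is defined.

Suppose that $\delta=\delta(x)\le\pi/2$. Then $\Phi(e^wx)$ tends to $0$ as $w$
tends radially to some $w_0$ with $|w_0|=\delta$. By the metric estimate, a power
of $\Phi$ is Lipschitz for $g$. Hence
$$v(e^wx)\le\alpha\log|w-w_0|+{\rm const}$$
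on the disc, for some $\alpha>0$. Apply the Cauchy--Schwarz inequality along the
rays of a sector with vertex $w_0$. It gives
$$\liminf_{L\ra\infty}\ L^{-1}\int_{|w|<\delta}e_L(e^wx)\,dw>0 .$$
For fixed $w$, the map $x\mapsto e^wx$ is injective and preserves volume. So by
(\ref{energy}), Fubini's theorem and Fatou's lemma, these points $x$ form a null set.

Thus $\delta(x)>\pi/2$ for almost all $x$. The exponential map of $Sp(1)$ sends
the circle $|w|=\pi/2$ onto a fibre of the Hopf fibration. So the image of this
circle under $w\mapsto e^wx$ is a closed orbit of $\zeta_1$, of period dividing
$2\pi$. The algebraic automorphism $\exp(2\pi\zeta_1)$ therefore fixes a set of
positive measure and is the identity. This proves the claim.

\medskip
Now $\Proj R$ is a K-polystable log Fano pair, so the group of graded automorphisms
is reductive [ABHX, Thm.~1.3].

Finally, let $M$ be a reflexive module of rank one over the completion $\hat R$.
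This ring is Cohen--Macaulay and its singular locus has codimension at least $4$.
So $\H^1(\ccO)$ vanishes on its regular locus, and the Euler vector field lifts to
$M$. The generalized eigenspaces of the lift show that $M$ is the completion of a
graded module. Hence $\Cl(Y_0)=\Cl(\hat R)$, and the same argument applies to any
cone. Let $\xi\in\Cl(Y_0)$ correspond to an $f$-ample divisor. Then $X_\xi\ra Y_0$
agrees with $f$ near the vertex. So $X_\xi$ is smooth near the central fibre, and
hence everywhere, by the $\C^*$-action.
\end{proof}

\subsection{Toric Cones}

Let $z_e,w_e$ be the coordinates on $T^*\C^m$, indexed by the edges of $\Gamma$.

\begin{lem}\label{toric}
For a cone $Y$ the following conditions are equivalent.\\
(i) The formal Poisson germ of $Y$ at the vertex is that of some $Y_\Gamma$.\\
(ii) A torus of dimension $3$ acts effectively on $Y$, preserving $\sigma$ and the
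grading.\\
(iii) $Y\cong Y_\Gamma$ as a Poisson variety, and the grading is obtained by giving
$z_e$ and $w_e$ the weights $1+x_e$ and $1-x_e$, for some integers $x_e$.
\end{lem}

\begin{proof}
Assume (ii). The action is Hamiltonian, because $\sigma$ has an invariant primitive.
By [Na3, Thm.~5.8], $Y$ is analytically isomorphic, with its symplectic form and
vertex, to the toric hyperk\"ahler variety of a unimodular system of vectors in
$\Z^3$. Two proportional vectors would give singularities in codimension $2$. A
unimodular system in $\Z^3$ without proportional vectors is given by edges of $K_4$
(see [Nag]). This gives (i).

Assume (i). In the group of formal automorphisms which rescale $\sigma$, maximal tori
are conjugate [XZ, \S6]. So we may assume that our $\C^*$ lies in the standard torus
of rank $4$ acting on $Y_\Gamma$. Passing to $\C^*$-finite functions gives (iii).
Clearly (iii) implies (ii).
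\end{proof}

We call such a cone {\em toric}. By Proposition \ref{reduction}, Theorem \ref{main}
is a consequence of the next statement.

\begin{thm}\label{cone-thm}
Every cone is toric.
\end{thm}

\section{The Source of a Resolution}

\subsection{The Open Cell}

Let $Y=\Spec R$ be a cone and $\pi:X\ra Y$ a resolution. The fixed locus of $\C^*$ on
$X$ is smooth and projective. We say that a tangent direction at a fixed point has
weight $w$ if a homogeneous coordinate along it has weight $w$. The weights come in
pairs $(w,2-w)$.

The {\em cell} of a fixed component is the set of points which converge to it as
$t\ra0$. It is smooth and locally closed, and its codimension is the number of
negative weights. The cells can be ordered so that their initial unions are open
[BB]. Exactly one cell $U$ is open. Its fixed component $F$ is the {\em source}, and
we write $p:U\ra F$ for the limit map. The source of an arbitrary $X_\xi$ is the image
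of the source of a resolution dominating it.

The only weights along $F$ are $0$, $1$ and $2$. Hence
$$T_X|_F=T_F\oplus E\oplus\Omega_F,$$
where $E$ is a symplectic vector bundle of rank $6-2\dim F$. A prime divisor contained
in $X\setminus U$ is called a {\em boundary divisor}. If there is none, then
$R=\ccO(U)$.

\begin{lem}\label{cell}
(i) The symplectic manifold $U$ is canonically determined by $(F,E)$.\\
(ii) $F$ is rationally connected, and $\rho=\rho(F)+N$, where $N$ is the number of
boundary divisors.\\
(iii) Let $V\subset X$ be an open union of cells whose complement has codimension at
least $2$. Then $\H^i(V,\ccO)$ and $\H^i(X,\ccO)$ agree in weight one, for all $i$.
\end{lem}

\begin{proof}
(i) The graded Poisson algebra $p_*\ccO_U$ is generated over $\ccO_F$ in degrees $1$
and $2$. Its degree one part is $E$. Its degree two part is an extension of $T_F$ by
$S^2E$, and acts on $E$ through the bracket. So it is the Atiyah algebroid of the
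symplectic bundle $E$. The only relations identify the two copies of $S^2E$.

(ii) The variety $\Proj R$ is log Fano, hence rationally connected [Zha], and it
dominates $F$. We have $\Pic U=\Pic F$, and all units on $U$ are constant. This gives
the formula.

(iii) The local cohomology of $\ccO_X$ along a cell of codimension $c$ has weights at
least $c$.
\end{proof}

\begin{lem}\label{weight-one}
If $Y$ is balanced and the vertex is a leaf, then $R_1=0$. If moreover $X$ has no
boundary divisor, then $\H^i(F,E)=0$ for all $i$.
\end{lem}

\begin{proof}
Derivations preserve the iterated singular loci, so they all vanish at the vertex.
Hence those of degree $-1$ kill $R_1$. The products $g\partial$, with $g\in R_1$ and
$\partial$ of degree $-1$, span an ideal in the Lie algebra of derivations of degree
$0$. This ideal maps $(R_1R)^k$ into $(R_1R)^{k+1}$, so it consists of nilpotent
elements. By reductivity it is zero. Taking $\partial=\{g,\cdot\}$ gives $g=0$. The
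second statement follows from Lemma \ref{cell}(iii), since $\H^i(F,E)$ is the weight
one part of $\H^i(U,\ccO)$.
\end{proof}

\subsection{Boundary Divisors}

Let $D_1,\dots,D_N$ be the boundary divisors of $X$ and $v_1,\dots,v_N$ their
valuations. For $J\subset\{1,\dots,N\}$ put
$$R_J=\{g\in\ccO(U)\mid v_j(g)\ge0\text{ for all }j\in J\},\qquad Y_J=\Spec R_J .$$

\begin{lem}\label{delete}
$Y_J$ is a cone of rank $\rho(F)+|J|$. It has a resolution with open cell $U$ and
boundary divisors $D_j$, $j\in J$. Every resolution of $Y_J$ is an open subset of a
resolution of $Y$, and the two have the same open cell.
\end{lem}

\begin{proof}
Let $\xi=\sum_{j\notin J}D_j$. This divisor is ample on $X_\xi$, so its complement is
affine. This complement is $Y_J$. As $R_J\subset\ccO(U)$, the grading is positive. The
map $\Cl(Y)\ra\Cl(Y_J)$ is onto. For generic $\eta$ and $k\gg0$, the resolution
$X_{k\xi+\eta}$ restricts over $Y_J$ to the resolution defined by $\eta$. If $\eta$ is
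ample on $X$, the sections of its multiples have no base point on $U$. We then get a
crepant birational morphism from $U$ to this resolution, and such a morphism between
manifolds is an open immersion.
\end{proof}

The cones $Y_J$ need not be balanced.

\begin{lem}\label{exists}
Suppose that $\rho\ge2$ and that no resolution has a boundary divisor. Then $\rho=2$,
and for some $\xi\ne0$ the source of $X_\xi$ is a curve in $\Sing X_\xi$.
\end{lem}

\begin{proof}
Consider the classes of which some multiple has a section not vanishing identically on
$F$. They form a polyhedral cone $\Sigma$, because the Cox ring is finitely generated.
It contains no line, because a homogeneous function which does not vanish on $F$ is
constant. Let $\xi$ span an extremal ray of $\Sigma$.

Suppose that the source of $X_\xi$ is a point. Take a homogeneous section of a multiple
of $\xi$ which does not vanish there. Its zero divisor is then a non-empty union of
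boundary divisors, on any resolution dominating $X_\xi$. This is excluded.

So the source has positive dimension, and its general point $x$ lies on a leaf of
positive dimension. The map $X\dashrightarrow X_\xi$ sends a general point of $F$ to
$x$. If $\eta$ is $\Q$-Cartier at $x$, then $k\xi\pm\eta\in\Sigma$ for $k\gg0$, and so
$\eta\in\Q\xi$. Hence the local class group at $x$ has rank at least $\rho-1$. By (A) we
have $\rho=2$, and $x$ lies on a $2$-dimensional leaf. The fixed locus in a leaf is
isotropic, so the source is a curve.
\end{proof}

\begin{lem}\label{horizontal}
If $F=\P^1$, then at most one $v_j$ is trivial on $\C(F)$.
\end{lem}

\begin{proof}
Suppose that $v_1$ and $v_2$ are trivial on $\C(F)$. By Lemma \ref{delete} we may assume
that $N=2$. Let $t$ be a coordinate on $F$ and let $\xi$ be the closure of
$p^{-1}(\infty)$. Then $X_\xi\setminus\xi$ is affine, and its coordinate ring is
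non-negatively graded with degree zero part $\C[t]$. Its fixed locus is therefore
$\Spec\C[t]$. By (A), some non-zero combination $aD_1+bD_2$ is principal at a general
point of this line. So it is the divisor of a homogeneous function $g$ over an open
subset $V$ of the line. Then $g$ is a unit on $p^{-1}(V)$, so $g\in\C(t)$. This gives
$a=b=0$, a contradiction.
\end{proof}

Suppose now that there is exactly one boundary divisor $D$. Let $G$ be the fixed
component whose cell is dense in $D$. It has a single negative weight $-w$. For
$x\in G$ let $C_x$ be the closure of the unique non-trivial orbit which tends to $x$ as
$t\ra\infty$.

\begin{lem}\label{orbits}
Assume that $F=\P^d$ with $d\ge0$. After replacing $X$ by another resolution with the
same open cell, we can find a nef divisor $H$ with $H|_F=\ccO(1)$, and $H=0$ if $d=0$,
such that the following hold.\\
(i) Each $C_x$ is a smooth rational curve which starts on $F$. We have $H\cdot C_x=0$,
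$D\cdot C_x=1$ and $w\le2$.\\
(ii) A function of weight one on $U$ is regular along $D$ if and only if it vanishes on
all the $C_x$.\\
(iii) The set $S\subset F$ of starting points has dimension at most $1$, and it maps
finitely to $\Sing X_H$.
\end{lem}

\begin{proof}
Let $d>0$. Choose a linear form $x_0$ on $F$ such that all quotients $x_i/x_0$ are regular
along $D$, and let $H$ be the closure of $p^{-1}(x_0=0)$. The $x_i/x_0$ are sections of
$H$ of weight $0$, without common zero on $U$. So $U$ is the open cell of the resolution
$X=X_{H+\varepsilon D}$, and $H$ is nef on it.

For a linearized line bundle and a fixed point $y$, let $\wt(y)$ be the weight of a
homogeneous local generator. For a nef bundle, $\wt$ does not decrease from the start to
the end of an orbit. It increases strictly if the orbit has positive degree. A section
which is non-zero on the cell of $y$ has weight at least $\wt(y)$.

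Let $y$ be the starting point of $C_x$. For the ample class $H+\varepsilon D$, the minimum
of $\wt$ on $D$ is attained on $G$. So $y\notin D$. This gives $D\cdot C_x=1$ and
$\wt_D(y)=0$. The section $1$ of $H$ is non-zero on $D$, so
$$0=\wt_H(F)\le\wt_H(y)\le\wt_H(x)\le0 .$$
Thus $H\cdot C_x=0$, and the ample class has the same weight at $y$ as on $F$. This forces
$y\in F$. Since the weights at $y$ are at most $2$, we have $w\le2$ and $C_x$ is smooth.

For (ii), let $s$ be a homogeneous local equation of $D$ near $x$. It has weight $-w$,
while functions on the cell of $G$ have non-negative weight. So a function $g$ of weight
one has at most a simple pole along $D$, and can have one only if $w=1$. In that case
$sg|_D$ is pulled back from $G$, and its value at $x$ can be computed along $C_x$.

For (iii), the map $X\ra X_H$ is finite on $F$ and contracts the $C_x$. The image of $S$
is fixed by $\C^*$, so it is isotropic in the singular leaves.
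\end{proof}

\subsection{Sources of Toric Cones}

Let $Y$ be toric. The source of a resolution contains a point fixed by the
$3$-dimensional torus. Such a point corresponds to a spanning tree of $\Gamma$. It has a
chart $\C^6$, on which one of $z_e,w_e$ is non-zero for each edge $e$ outside the tree.
This chart lies in $U$. So every boundary divisor is one of the divisors $z_e=0$ or $w_e=0$.

\begin{lem}\label{toric-source}
Let $Y$ be a toric cone, and consider the condition that no resolution of $Y$ has a point
as its source.\\
(i) If $\rho=1$ and the condition holds, then every resolution is of one of three types:
\begin{itemize}
\item[(a)] $F=\P^1$, and for each $z\in F$ some non-zero function of weight one on $U$
vanishes on $p^{-1}(z)$;
\item[(b)] $F=\P^2$ and $U=T^*\P^2\times\C^2$;
\item[(c)] $F=\P^3$ and $U=T^*\P^3$.
\end{itemize}
(ii) If $\rho=2$, then some resolution has a boundary divisor.\\
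(iii) If $\rho=2$, the condition holds and $X$ has a boundary divisor $D$, then either
$F=\P^3$, or $F=\P^1$ and the valuation of $D$ is trivial on $\C(F)$.
\end{lem}

\begin{proof}
(i) A resolution is $T^*\P(V)$ with $\dim V=4$, or $T^*\P(V)\times\C^2$ with $\dim V=3$.
The grading is positive, so the weights on $V$ differ by at most one. Write
$V=V_0\oplus V_1$. The source is $\P(V_0)$. If $V_1\ne0$, the other resolution has source
$\P(V_1^*)$. So either $V_1=0$ or $\dim V_0=\dim V_1=2$. In the last case the functions of
weight one are the products of a linear form on $V_0$ with a linear form on $V_1^*$.

(ii), (iii) Here $Y=Y_5$. Write the coordinates $z_e$ as $a_1,a_2,b_1,b_2,c$, where $K$
acts on $a$, $b$, $c$ by three characters with sum zero. Write the corresponding $x_e$ as
$\alpha_i,\beta_j,\gamma$. We may add to $(\alpha,\beta,\gamma)$ any three integers with sum
zero. Positivity means that
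$$|\alpha_1-\alpha_2|\le1,\qquad|\beta_1-\beta_2|\le1,\qquad|\alpha_i+\beta_j+\gamma|\le2 .$$
Suppose that two of the five numbers, belonging to different letters, are $\pm1$ and the
others are $0$. Then some resolution has a chart $\C^6$ with all weights $1$, so its source
is a point.

We can arrange this whenever $\alpha_1\ne\alpha_2$. Normalize $\alpha=(0,1)$. If
$\beta=(0,1)$, then $-2\le\gamma\le0$. Replacing $\alpha$ or $\beta$ by $(-1,0)$ adds one to
$\gamma$, so we can reach $\gamma=0$. If $\beta=(0,0)$, then $-2\le\gamma\le1$, and we can reach
$\gamma=\pm1$. The same holds whenever $\beta_1\ne\beta_2$.

There remains the case $\alpha=\beta=0$, where by symmetry $-2\le\gamma\le0$. Let $\xi$ be
the divisor $c=0$. Then $X_\xi\setminus\xi$ is $M_4$, with $V=\C^2\oplus\C^2$, and the weights of
the two summands differ by $\gamma+1$. It is positively graded, so $\xi$ is a boundary divisor
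of any resolution dominating $X_\xi$. This proves (ii).

In the same case $SL_2\times SL_2$ commutes with $\C^*$, so it preserves $D$. Hence $D$ is $c=0$
or the divisor of the dual coordinate. By Lemma \ref{delete}, $F$ is the source of a resolution
of $M_4$. So it is $\P^3$, or a line on which $SL_2\times SL_2$ acts transitively. An invariant
valuation on the function field of this line is trivial.
\end{proof}

\section{Cones of Rank One}

We shall repeatedly use the following remark. Let $C$ be a rational curve in a smooth threefold
$F$. The sections of $\Omega_F|_C$ are complete curves in $T^*F$. If $F$ is covered by rational
curves with $-K_F\cdot C=2$, then the general one has $T_F|_C=\ccO(2)\oplus\ccO^2$, and these
sections cover a divisor. So in this case $T^*F$ cannot map birationally to an affine variety
without contracting a divisor.

\begin{prop}\label{rank-one}
A balanced cone of rank one whose vertex is a leaf is isomorphic to $M_4$, and is toric.
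\end{prop}

\begin{proof}
We have $R_1=0$ by Lemma \ref{weight-one}. We distinguish cases according to $\dim F$. If
$\dim F>0$, there is no boundary divisor and $E$ has no cohomology.

\medskip\noindent
{\em $\dim F=0$.} Here $U$ is a symplectic vector space $W$ with all weights $1$. There is one
boundary divisor $D$. We use the notation of Lemma \ref{orbits}. We have $w=1$, and each $C_x$
is the closure of a line in $W$. This gives an injective map $G\ra\P(W)$. Its image spans $\P(W)$,
by Lemma \ref{orbits}(ii).

Let $d=\dim G\le2$. The weights at $x$ are $-1$, $3$, then $0$ and $2$ with multiplicity $d$, and
$1$ with multiplicity $4-2d$. Split $T_X|_{C_x}$ into equivariant line bundles and compare the
weights at the two ends. We get
$$T_X|_{C_x}=\ccO(2)\oplus\ccO(1)^d\oplus\ccO^{4-2d}\oplus\ccO(-1)^d\oplus\ccO(-2).$$
So $G$ is embedded in $\P(W)$. The fibre at the origin of the positive part is the affine tangent
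space $T_x\subset W$ of $G$. The fibre of the non-negative part is its symplectic orthogonal
$T_x^\perp$. By (B), the Hilbert scheme is smooth of dimension $4$ at $C_x$.

A small deformation of $C_x$ meets $D$ once. Linear functions have at most simple poles along $D$,
so the deformation is an affine line in $W$, with direction in $G$. Those with direction $x$ form
a smooth $\C^*$-invariant germ in $W/x$, with tangent space $T_x^\perp/x$. Such a germ is linear.
Hence $T_x^\perp$ lies in the exceptional locus.

The union of the $T_x^\perp$ is the cone over the dual variety of $G$. As $\pi$ is small, this dual
variety is not a hypersurface. A smooth projective variety of dimension at most $2$ with this
property is linear [Ein]. This is impossible, because $G$ spans $\P(W)$.

\medskip\noindent
{\em $\dim F=1$.} Then $F=\P^1$ and $\chi(E)=4$, a contradiction.

\medskip\noindent
{\em $\dim F=2$.} Then $F=\P^2$. The bundle $E$ has $c_1=0$ and no sections, so it is stable. By the
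Grauert--M\"ulich theorem it is trivial on a general line $C$. The normal bundle of $C$ in $X$ is
$\ccO(1)\oplus\ccO^2\oplus\ccO(-1)\oplus\ccO(-2)$. By (B) the deformations of $C$ are unobstructed, and
they cover a fourfold. So a general deformation $C'\subset U$ lies outside the central fibre, and
hence in a fibre $P\cong\P^2$ of $\pi$.

The line bundle on $X$ extending $\ccO_F(1)$ has degree one on $C'$. So $C'$ is a line in $P$, the set
$P\setminus U$ is finite, and $p:P\dashrightarrow F$ is given by linear forms.

Suppose that $p$ has rank $3$. Then $P$ is a section of $U\ra F$ outside a finite set. Since $E$ and
$\Omega_F$ have no sections, $P=F$, which is absurd. Suppose that $p$ has rank $2$. Then the general
lines in $P$ are sections of $U$ over one line $\ell\subset F$, on which $E$ is trivial. As
$\H^0(\Omega_F|_\ell)=0$, such a section is determined by its value at one point. But any two lines in
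$P$ meet. So this case does not occur.

\medskip\noindent
{\em $\dim F=3$.} Then $U=T^*F$, and $F$ is a Fano threefold of Picard number one. Unless it is $\P^3$
or a quadric, it is covered by rational curves of anticanonical degree $2$ [IP]. This is excluded by
the remark above. On the quadric, the lifts of the lines cover the divisor of isotropic covectors. So
$F=\P^3$ and $R=\ccO(T^*\P^3)$.
\end{proof}

\section{Two Special Sources}

\subsection{The Source $\P^3$}

\begin{prop}\label{p-three}
If $Y$ is balanced and $F=\P^3$, then $X$ has no boundary divisor.
\end{prop}

\begin{proof}
We first describe the boundary divisors, without assuming that $Y$ is balanced.

\begin{claim}
For each boundary divisor $D$ there is a line $\ell\subset F$ such that $D$ is the inverse image in
$T^*Bl_\ell F$ of the exceptional divisor.
\end{claim}

By Lemma \ref{delete} we may assume that $D$ is the only boundary divisor, and use Lemma \ref{orbits}.
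All weights on $X$ are even. So $G$ is a surface, and the curves $C_x$ give an injective map from $G$
to the space of lines in the fibres of $T^*F$.

Suppose that $S$ is a point $z$. Then the union of the $C_x$ is a smooth $\P^3$, the closure of
$T_z^*F$, and it meets $F$ transversally. Perform the Mukai flop of this $\P^3$ in the analytic
category, as in [CMSB, Lemma 8.2]. The source of the flop is $Bl_zF$, and its open cell is $T^*Bl_zF$.
The lines through $z$ have anticanonical degree $2$ on $Bl_zF$. This contradicts the fact that $\pi$ is
small.

So $S$ is a curve. Let $X^+$ be the flop of $X\ra X_H$, with source $F^+$. Outside finitely many
fibres it is a Mukai flop. The exceptional locus $Z$ of $X\ra X_H$ meets $F$ in dimension at most $1$.
At a general point of $S$, the leaf has weights $(0,2)$ and the plane has weights $(2,2)$. So the normal
space of $Z$ is the normal space of $S$ in $F$. Hence $F^+$ is the blow-up of $F$ along $S$ near this
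point. The inverse image of the exceptional divisor in $T^*F^+$ is a boundary divisor of $X$, so it is $D$.

Consider a general line through a general point $z\in S$. Its strict transform in $F^+$ has normal bundle
$\ccO(1)\oplus\ccO$. It lifts to $T^*F^+$ by means of the covectors which annihilate the plane spanned by
the line and $T_zS$. Over a general point $q\in F$, these lifts fill the cone over the dual of the plane
curve obtained by projecting $S$ from $q$. So they cover a divisor unless $S$ is a line. This proves the
claim.

\medskip
Let $\ell_1,\dots,\ell_N$ be the resulting lines. Suppose that two of them are disjoint, and let $F'$ be the
blow-up of $F$ along both. Every prime divisor of $T^*F'$ is a prime divisor of $Y$. So $T^*F'$ maps to $Y$
and contracts no divisor. But the common transversals cover $F'$ and have anticanonical degree $2$. Hence
any two of the lines meet. So they all pass through one point, or all lie in one plane.

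The connected group of graded automorphisms of $R$ acts on $U=T^*\P^3$. It is the product of $\C^*$ with
the connected stabilizer of the lines in $PGL_4$. If $N=1$, this stabilizer is a proper parabolic subgroup.
If $N\ge2$, it contains as a normal subgroup the transvections with the common point as centre, or those
with the common plane as axis. In neither case is it reductive.
\end{proof}

\subsection{Point Sources}

\begin{prop}\label{point}
Let $Y$ be a balanced cone of rank $\rho\ge2$, and assume that all cones of smaller rank are toric. If the
source of some resolution is a point, then $Y$ is toric.
\end{prop}

We have $U=W$, a symplectic vector space with all weights $1$, and there are $\rho$ boundary divisors. Let
$A_j\subset W$ be the common kernel of the linear forms which are regular along $D_j$.

Suppose that $Y_J$ is toric. Then $W$ is the chart of a spanning tree of $\Gamma$, with symplectic
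coordinates $x_i,y_i$ indexed by the three edges of the tree. The divisors $D_j$, $j\in J$, correspond to
the remaining edges. Along $D_j$, the coordinate $x_i$ has order $r_i$ and $y_i$ has order $-r_i$, where
$r$ is the vector of coefficients of the fundamental cycle of the edge, suitably oriented. The tree is a
star or a path. So up to sign the vectors $r$ are distinct members of one of the lists
$$(1,-1,0),\ (0,1,-1),\ (-1,0,1)\qquad\text{or}\qquad(1,1,0),\ (0,1,1),\ (1,1,1).$$
Thus $A_j$ is an isotropic coordinate subspace of dimension $2$ or $3$. We call it a {\em plane} or a
{\em Lagrangian}. We say that two subspaces {\em meet} if their intersection is non-zero, and otherwise that
they are {\em disjoint}.

Apply this to $J=\{j\}$. The quadratic monomials which are regular along $D_j$ span the Lie algebra of the
parabolic subgroup $P_j\subset Sp(W)$ stabilizing $A_j$. So $P_j$ preserves $R_{\{j\}}$. Since
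$R=\bigcap_jR_{\{j\}}$, it suffices to find a maximal torus of $Sp(W)$ which stabilizes all the $A_j$.

The two lists also give the following rules. The first two hold whenever the cones $Y_J$ with $|J|=2$ are
toric. The last two hold whenever those with $|J|=3$ are toric.
\begin{itemize}
\item[(1)] The $A_j$ are distinct, and at most one is a Lagrangian. A plane is contained in the Lagrangian or
is disjoint from it.
\item[(2)] Two planes which meet span a Lagrangian subspace. For two disjoint planes, $A_i\cap A_j^\perp$ is
a line.
\item[(3)] Among three planes, the number of pairs which meet is even.
\item[(4)] If one of the $A_j$ is a Lagrangian, then two planes meet if and only if both or neither lie in it.
\end{itemize}

\begin{claim}\label{independent}
If the $A_j$, $j\in J$, are pairwise disjoint, then their sum is direct.
\end{claim}

\begin{proof}
Replace $Y$ by $Y_J$ and put $N=|J|\ge2$. Let $X_j$ be the resolution of $Y_{\{j\}}$ with open cell $W$. It is
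$T^*\P^3$ or $T^*\P^2\times\C^2$, and its central fibre is the projective closure of $A_j$. Let
$\theta=\sum a_jD_j$, where the $a_j$ are generic positive integers with ratios close to $1$, and let
$X=X_\theta$.

The sections of the multiples of $\theta$ have no base point on $X_j$. On $W$ we use the section $1$. Let $a$
be a point at infinity of $A_j$. For each $i\ne j$ choose a linear form $l_i$ which vanishes on $A_i$ but not
at $a$. The product $l=\prod_{i\ne j}l_i$ has a pole of order at most $N-2$ along each $D_i$ with $i\ne j$, and it
generates $\ccO((N-1)D_j)$ at $a$. So $l^{a_j}$ is a section of $(N-1)\theta$ which does not vanish at $a$. The base
locus is closed and invariant and misses the central fibre, so it is empty.

We obtain crepant birational morphisms $X_j\ra X$, which are open immersions. The union $V$ of their images is a
union of cells, and its complement has codimension at least $2$. The divisors $X_j\setminus W$ are pairwise
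disjoint and closed in $V$. By Lemma \ref{cell}(iii), $\H^1(V,\ccO)$ vanishes in weight one. So the map
$$W^*\ra\bigoplus_j\H^1_{D_j}(X_j,\ccO)_1,$$
which takes a linear form to its polar parts, is onto. Its $j$-th component has image $A_j^*$. Hence
$W^*\ra\bigoplus_jA_j^*$ is onto.
\end{proof}

\begin{proof}[Proof of Proposition \ref{point}]
If $\rho=2$ we are done, because two parabolic subgroups contain a common maximal torus.

Let $\rho=3$. By (A) the vertex is a leaf, so $R_1=0$. This means that $A_1+A_2+A_3=W$. Suppose that the $A_j$
are planes. Then the sum is direct. The lines $K_{ij}=A_i\cap A_j^\perp$ satisfy $K_{ij}\ne K_{ik}$, because
$\sigma$ is non-degenerate. So $W$ is the direct sum of these six lines, and $K_{ij}$ pairs only with $K_{kj}$. This
decomposition defines the required torus.

Suppose that $A_3$ is a Lagrangian. If it contains one of the planes, say $A_1$, then $P_1\cap P_3$ is parabolic,
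and it has a maximal torus in common with $P_2$. Otherwise $A_3$ is disjoint from both planes. By Claim
\ref{independent} the planes meet, since $2+2+3>6$. So $A_1+A_2$ is a Lagrangian complement to $A_3$. A basis of it
adapted to $A_1$ and $A_2$ defines the required torus.

Finally we show that $\rho\ge4$ is impossible. Choose four of the subspaces. If one is a Lagrangian, then by (4) the
number of meeting pairs among the three planes is $1$ or $3$. This contradicts (3). So all four are planes. By (3) they
fall into two classes, such that two planes meet if and only if they lie in different classes. By Claim
\ref{independent}, the planes in one class have a direct sum. So no class has four members. A class cannot have three
members, because the fourth plane would meet three independent subspaces. If the classes are $\{A_1,A_2\}$ and
$\{A_3,A_4\}$, then (2) gives
$$A_3=(A_1\cap A_2^\perp)+(A_2\cap A_1^\perp)=A_4 .$$
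This contradicts (1).
\end{proof}

\section{Proof of Theorem \ref{main}}

We prove Theorem \ref{cone-thm} by induction on $\rho$. Being toric depends only on the formal germ, and so does the
rank. By Proposition \ref{reduction} we may therefore assume that $Y$ is balanced. If the vertex is not a leaf, then $Y$
is toric by (A). So we assume that it is a leaf. Then $\rho\ge1$ and $R_1=0$. The case $\rho=1$ is Proposition
\ref{rank-one}. By Proposition \ref{point} we may also assume that no resolution of $Y$ has a point as its source. By
Lemma \ref{delete} the same then holds for all the cones $Y_J$.

\subsection{The Case $\rho=2$}

\begin{claim}\label{curve-source}
If the source of some $X_\xi$, $\xi\ne0$, is a curve in $\Sing X_\xi$, then $Y$ is toric.
\end{claim}

\begin{proof}
Let $X\ra X_\xi$ be a resolution. Its source $F$ lies in the exceptional locus. Near a general point of $F$, this locus
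is a $\P^2$-bundle over a leaf with weights $(0,2)$. Let $u_1,u_2\ge0$ be the weights of the plane at this point. The
normal weights are $2-u_1$ and $2-u_2$. They are positive, because directions of weight $0$ are tangent to $F$. So
$(u_1,u_2)$ is $(0,0)$, $(0,1)$ or $(1,1)$. In the last case we pass to the flop, where the weights are $(0,1)$.

We obtain a fibration $q:F\ra\P^1$ with general fibre $\P^2$ or $\P^1$. By Lemma \ref{cell}(ii) we have $\rho(F)=2$, and
there is no boundary divisor. So $R=\ccO(U)$. By Lemma \ref{cell}(i), it suffices to find a torus of dimension $3$ acting
effectively on $(F,E)$.

If the general fibre is $\P^2$, then $q$ is a $\P^2$-bundle [Mor, Thm.~3.5]. So $F$ is a toric threefold, and we are done.

Otherwise $F$ is a Hirzebruch surface. The general fibre is a line in a plane, and on it $E=\ccO(1)\oplus\ccO(-1)$. By Lemma
\ref{weight-one}, the sheaves $q_*E$ and $R^1q_*E$ have no cohomology. So $R^1q_*E=0$ and $q_*E=\ccO(-1)^2$. It follows that
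$E=\ccO(1)\oplus\ccO(-1)$ on every fibre. We get an exact sequence
$$0\ra\ccL\ra E\ra\ccL^{-1}\ra0$$
with $q_*\ccL=\ccO(-1)^2$. Hence $F=\P^1\times\P^1$, and $\ccL$ has degree $1$ on the fibres and $-1$ on the horizontal lines.

The extension class lies in $\H^0(\ccO(2))\otimes\H^1(\ccO(-2))$. If it is non-zero, then $E$ is trivial on a general
horizontal line. The normal bundle of this line in $X$ is then $\ccO^4\oplus\ccO(-2)$, which contradicts (B). So
$E=\ccL\oplus\ccL^{-1}$, and the required torus exists.
\end{proof}

Assume that the hypothesis of the claim fails. We derive a contradiction. By Lemma \ref{exists}, some resolution has a
boundary divisor $D$. Its source is not a point, so $\rho(F)=1$ and $D$ is unique. The cone $Y_\emptyset$ has rank one and is
toric. So $U$ is of one of the three types in Lemma \ref{toric-source}(i). We use the notation of Lemma \ref{orbits}. As
$R_1=0$, no non-zero function of weight one on $U$ vanishes on all the $C_x$.

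\medskip\noindent
{\em Type (a).} If $S$ is a point, then all the $C_x$ lie over it, and some non-zero function of weight one vanishes on them.
If $S=F$, then $X_H$ satisfies the hypothesis of Claim \ref{curve-source}. Both are excluded.

\medskip\noindent
{\em Type (b).} Here $U=T^*\P^2\times\C^2$. We have $w=1$, and the projection of $C_x\cap U$ to $\C^2$ is a line $u(x)$. The map
$u:G\ra\P^1$ is not constant. The union of the $C_x$ lies in the central fibre, so it is isotropic. It dominates $\C^2$, so it
cannot lie in a single fibre $T_z^*\P^2\times\C^2$. Hence $S$ is a curve.

Let $Z$ be the exceptional locus of $X\ra X_H$. Let $x\in G$ be general, and let $z\in S$ be the starting point of $C_x$. Near
$z$, the set $Z$ is a $\P^2$-bundle over a leaf with weights $(0,2)$. So $Z$ is smooth of dimension $4$, and $Z\cap F=S$ near $z$.
Since the plane is isotropic, the weight one part of $T_zZ$ is a line. This line is $u(x)$.

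Now consider $F\times\C^2\subset U$. The central fibre has dimension at most $3$. So for $y\in\C^2$ outside a finite union $\Lambda$
of lines, $F\times\{y\}$ lies over a non-zero point of $Y$. By (A) it is then a whole fibre of $\pi$. As $H$ is ample on it, it is
disjoint from $Z$.

The set $Z\cap(F\times\C^2)$ is $\C^*$-invariant, so near $z$ it is contained in $S\times\Lambda$. But it has dimension at least
$4+4-6=2$ at $z$. So it contains $S\times L$ for one of the lines $L\subset\Lambda$. Then $u(x)=L$. Thus $u$ is constant, a
contradiction.

\medskip\noindent
{\em Type (c).} This is excluded by Proposition \ref{p-three}.

\subsection{The Case $\rho\ge3$}

Choose a resolution $X$ with the largest possible number $N$ of boundary divisors. By Lemma \ref{delete}, no resolution of
$Y_\emptyset$ has a boundary divisor. Lemma \ref{exists} gives $\rho(F)\le2$, so $Y_\emptyset$ is toric by induction. Lemma
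\ref{toric-source}(ii) excludes $\rho(F)=2$. Since $F$ is not a point, $\rho(F)=1$ and $N=\rho-1\ge2$.

Each $Y_{\{j\}}$ has rank two, so it is toric. By Lemma \ref{toric-source}(iii), either $F=\P^3$, or $F=\P^1$ and every $v_j$ is
trivial on $\C(F)$. The first alternative contradicts Proposition \ref{p-three}, and the second contradicts Lemma \ref{horizontal}.
This completes the proof of Theorem \ref{cone-thm}, and hence of Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{main-cor}}

(i) Remove the leaves of codimension at least $8$. At a point of any other leaf, cut $Y$ by $2n-6$ general functions which are
transverse to the leaf. Near this point we obtain a sixfold with a small symplectic resolution, to which Theorem \ref{main} applies. By
[Kal], $Y$ is formally the product of this sixfold with $\C^{2n-6}$. Artin approximation gives the analytic statement.

(ii) The map is a composition of flops [Kaw], and the intermediate varieties are smooth [Na1]. By Theorem \ref{main}, each flop is locally
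a map $X_{\Gamma,\theta}\dashrightarrow X_{\Gamma,\theta'}$. Join $\theta$ to $\theta'$ by a general path. Each wall crossing is a Mukai flop
[Kon]. \qed

\section{An Example}

Recall that the centre of a Mukai flop is a closed submanifold of codimension $k\ge2$ which is a $\P^k$-bundle. The following example
proves Theorem \ref{ex-thm}. Like the examples in [Wie, \S8], it is a quotient by a free action of order four.

\begin{ex}
Present $Y_5$ by letting $K=(\C^*)^2$ act on $(a,b,c)\in\C^2\times\C^2\times\C$ with weights $(1,0)$, $(0,1)$ and $(1,-1)$. Let
$a^*,b^*,c^*$ be the dual coordinates, and let $X_0\ra Y_5$ be the resolution given by $\theta=(1,1)$. Its exceptional locus has the two
components
$$Z_1=\{a^*=0,\ c^*=0\},\qquad Z_2=\{b^*=0,\ c=0\}.$$
They are $\P^2$-bundles over $T^*\P^1$, and they meet along $\P^1\times\P^1$. The central fibre consists of two $\P^2$-bundles over $\P^1$.

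The symplectic map
$$\iota:(a,b,c;\,a^*,b^*,c^*)\mapsto(b,a,c^*;\,b^*,a^*,-c)$$
has order four. It normalizes $K$ and fixes $\theta$. So it acts on $X_0$, where it exchanges $Z_1$ and $Z_2$. The function
$g=1+a_1a_2^*+b_1b_2^*$ is invariant, and has simple zeros on each $Z_i$. Let $\tilde X$ be the \'etale cover $\{t^4=g\}$ of the open set
$g\ne0$ in $X_0$. The inverse image of each $Z_i$ is irreducible. The automorphism $(\iota,\ t\mapsto\sqrt{-1}\,t)$ generates a free
symplectic action on $\tilde X$. Let $X$ be the quotient.

Then $X$ is a symplectic sixfold with a small contraction onto an affine variety. The same construction with $-\theta$ gives its flop. The
exceptional locus of $X$ is irreducible of dimension $4$. It is singular, because two of its branches meet in the central fibre. The centre of
a Mukai flop is covered by complete curves, so it lies in the exceptional locus. For $k=2$ it would be the whole exceptional locus, which is
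not smooth. For $k=3$ it would be a component of a fibre isomorphic to $\P^3$, and there is none. So $X$ admits no Mukai flop.
\end{ex}

We do not know whether this can happen when $X$ is projective.

\end{document}
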